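\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\VV{{\mathbb V}}
\def\ZZ{{\mathbb Z}}
\def\cE{{\mathcal E}}
\def\cO{{\mathcal O}}
\def\cS{{\mathcal S}}
\def\cW{{\mathcal W}}
\def\cK{{\mathcal K}}
\def\bM{\overline{M}}
\def\ord{{\rm ord}}
\def\age{{\rm age}}
\def\Sel{{\rm Sel}}
\def\SL{{\rm SL}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{The Kodaira Dimension of Selmer Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the moduli space of elliptic surfaces over $\PP^1$ of height $d$
with a Selmer class of order $n$ is of general type for every $n\geq 7$, once
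$d$ exceeds an absolute constant. Hence the parametrizations of $n$-Selmer
elements that exist for $n\leq 5$ have no analogue for $n\geq 7$. The proof
uses the Bogomolov expression of a vector bundle attached to the Selmer class,
twisted along the degenerate fibres.
\end{abstract}
\maketitle

\section{Introduction}
Let $E$ be an elliptic curve over $\CC(z)$ given by an equation
$$
y^2=x^3-3a\,x+2b \eqno(1)
$$
with binary forms $a$ and $b$ of degrees $4d$ and $6d$, and suppose that
$\Delta=a^3-b^2$ has $12d$ distinct zeros. The integer $d$ is the {\sl height}
of $E$. An element $v$ of the $n$-Selmer group of $E$ can be viewed as a genus
one fibration over $\PP^1$ without multiple fibres and with Jacobian $E$,
together with a divisor class of degree $n$ on the fibres. The pairs $(E,v)$
with $v$ of order $n$ have a moduli space $\cS_{n,d}$ of dimension $10d-2$. It
is a finite cover of the unirational moduli space of the curves $E$.

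For $n=2,3,4,5$ a genus one curve of degree $n$ is given by a binary quartic, a
ternary cubic, two quadrics or the Pfaffians of a $5\times5$ matrix, and Selmer
elements have integral models of this shape, see \cite{CFS,Fisher}. These
parametrizations underlie the computation of average sizes of Selmer groups by
de Jong \cite{dJ}, by Bhargava and Shankar \cite{BS}, and by Bhargava, Shankar
and Wang \cite{BSW}. Over $\CC(z)$ they present a Selmer element as a section
of a vector bundle on $\PP^1$. So the components of $\cS_{n,d}$ are unirational
for $n\leq5$, and a similar parametrization for a larger $n$ would have the
same consequence.

For arbitrary $n$ the spaces $\cS_{n,d}$ were studied by de Jong and Friedman
\cite{dJF}, who determined their components and the projective bundle in which
a general member embeds. Landesman \cite{Landesman} remarked that the
descriptions for $n\leq 5$ seem hard to generalize. He used the monodromy of
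these {\sl Selmer spaces} instead to compute Selmer averages over
${\mathbb F}_q(z)$ as $q\to\infty$; see also \cite{FLR}. Whether a
parametrization can exist for larger $n$ has remained open, and we know of no
result on the birational type of $\cS_{n,d}$ with $n\geq6$ and $d\geq3$.

In this paper we settle the question for all $n\geq 7$. We show that {\sl there
is an absolute constant $d_0$ such that every component of $\cS_{n,d}$ is of
general type for $n\geq 7$ and $d\geq d_0$} (Theorem \ref{main}). In particular
the general Selmer element of order $n\geq7$ and large height cannot be written
down with free parameters (Corollary \ref{noparam}). For $n=6$ our estimates
are exactly borderline, and we do not decide that case.

The proof has three parts. First we attach to $v$ a vector bundle $V$ on
$\PP^1$ which is flat away from the zeros of $\Delta$ and becomes trivial after
a small modification. By a theorem of Moriwaki \cite{Moriwaki} its Bogomolov
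expression is a pseudo-effective class on the moduli space. This expression was
used on Hurwitz spaces by Stankova-Frenkel \cite{StF} and by Deopurkar and
Patel \cite{DP}. We make it smaller by twisting with components of the
degenerate fibres and optimizing the resulting quadratic function, a technique
of van der Geer and Kouvidakis \cite{GK}; here we apply it to each local
summand of $V$ separately. Averaging over the multiples of $v$ gives a big
divisor $Z$ supported on the boundary (Theorem \ref{big}).

Next we construct a pluricanonical form $\Phi$ with controlled poles. It is the
geometric mean of the volume forms obtained by using $10d+1$ of the zeros of
$\Delta$ as coordinates.

Finally we show that $\Theta\Phi^k$ is regular on a smooth projective model for
every section $\Theta$ of $kZ$. As in the work of Harris and Mumford \cite{HM}
and of Tai \cite{Tai}, it is not enough to check this in codimension one. We
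estimate the order along an arbitrary divisor in terms of the tree formed by
the colliding zeros of $\Delta$.

We work over $\CC$. Throughout, $d$ is assumed to be larger than a suitable
absolute constant, and the constants implied in $O(1/d)$ are absolute. In
particular neither depends on $n$. Divisors have rational coefficients.

\section{Selmer Spaces and Their Boundary}\label{spaces}
We put $N=12d$. Let $W$ be the vector space of pairs $(a,b)$ and $W^{\circ}$
the open part where $\Delta$ has distinct zeros $z_1,\ldots,z_N$. A point of
$W^\circ$ gives a smooth elliptic surface $\pi:E\to\PP^1$ with $N$ nodal
fibres. Let $U$ be the complement of the $z_i$. The Selmer group
$$
\Sel_n(E)=H^1(\PP^1,R^1\pi_*\ZZ/n)\subset H^1(U,E[n])
$$
consists of the classes of $E[n]$-torsors $T$ on $U$ that are trivial near each
$z_i$. It is the reduction modulo $n$ of a lattice of rank $12d-4$, see
\cite{dJF,Landesman}. So $v$ has order $n$ if and only if its reduction in
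$\Sel_{n'}(E)$ is non-zero for every divisor $n'>1$ of $n$.

Let $\cW_d$ be Miranda's moduli space of minimal Weierstrass fibrations
\cite{Miranda}. Outside codimension $2$ their only automorphisms are $\pm1$.
Over the part of this open set that comes from $W^\circ$, the space $\cS_{n,d}$
is the finite \'etale cover whose fibre is the set of classes of order $n$ up
to sign.

The torsor $T$ defines a homomorphism
$\pi_1(U)\to\SL_2(\ZZ)\ltimes(\ZZ/n)^2$. A loop around $z_i$ acts on the
homology of a fibre by the transvection in a vanishing cycle $\lambda$. Its
fixed points in the fibre of $T$ form a coset of
$\langle\lambda\rangle\subset E[n]$.

Consider a disc that contains exactly two zeros, and loops $\gamma_1,\gamma_2$
around them whose product is the boundary. Let $\iota\geq0$ be the intersection
number of the two vanishing cycles. We say that the disc has {\sl type} $II$ if
$\iota=1$ and type $I_2$ if $\iota=0$. For type $II$ the two cosets meet, so
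$T$ is trivial over the disc. For type $I_2$ they differ by an element $c$ of
$E[n]/\langle\lambda\rangle\cong\ZZ/n$, defined up to sign. We call it the
{\sl charge}, as is customary in the physics literature, cf.\ \cite{PS}.

We fix a component $\cS$ of $\cS_{n,d}$ and a smooth projective model $X$ of
it. We choose $X$ such that the zeros of $\Delta$ define a morphism
$X\to\bM_{0,N}/{\mathfrak S}_N$, and such that every divisor of the
normalization of $\cW_d$ in $\cS$ appears on $X$. We say that these divisors
{\sl lie over} the corresponding divisors of $W$.

Let $D$ be any prime divisor of $X$. We work in a small polydisc around a
general point of $D$, where $D$ has equation $t=0$, and normalize orders by
$\ord(t)=1$. After adjoining a root $t^{1/\nu}$ the zeros become single-valued
and define a family of stable $N$-pointed curves. We write $\sigma$ for the
automorphism $t^{1/\nu}\mapsto e^{2\pi i/\nu}t^{1/\nu}$, and also for the
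permutation of the zeros that it induces.

An edge $e$ of the dual tree of the special fibre corresponds to a node with
equation $uu'=t^{\ell_e}$. We call $\ell_e\in\QQ_{>0}$ its {\sl length}. Its
{\sl size} $h_e\leq N/2$ is the number of zeros on its smaller side. For a
function $\varphi$ on the edges of all these trees we write
$$
[\varphi]=\sum_D\Big(\sum_e \ell_e\,\varphi(e)\Big)D .
$$
With $\psi_e=h_e(N-h_e)/(N-1)$ the divisor $\psi=[\psi_e]$ represents the
pullback of the sum $\sum\psi_i$ of the cotangent classes of $\bM_{0,N}$.

An edge of size $2$ determines a disc as above. The monodromy around a node is
quasi-unipotent and $\gamma_1\gamma_2$ has trace $2-\iota^2$, so $\iota\leq2$.
For $\iota=0$ and $\iota=2$ this monodromy is conjugate to
$\pm\left(\begin{smallmatrix}1&k\\0&1\end{smallmatrix}\right)$ with $|k|=2$ and
$|k|=4$ respectively.

The hypersurface $W-W^\circ$ has two components $W_{I_2}$ and $W_{II}$, the
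latter given by the resultant ${\rm Res}(a,b)$. At their general points two
zeros collide with the indicated type. Their difference vanishes to order $1/2$
along $W_{I_2}$ and to order $3/2$ along $W_{II}$.

\begin{definition}
Put $n^*=n$ for odd $n$ and $n^*=n/2$ for even $n$. A divisor $D$ over
$W_{I_2}$ is {\sl special} if the reduction of $v$ modulo $n^*$ is trivial on
the complement $U'\subset U$ of a small disc around the collision.
\end{definition}

\begin{lemma}\label{lengths}
If $D$ lies over $W_{II}$, its edge has length $\ell\geq3/2$. If $D$ lies over
$W_{I_2}$, then $\ell\geq1/2$, and $\ell\geq1$ unless the charge is $0$ or $D$
is special.
\end{lemma}
\begin{proof}
Only the last assertion needs proof. If $\ell<1$, then $\cS$ is unramified
along $D$, so the loop around $W_{I_2}$ sends $v$ to $\pm v$. This loop does
not change $T$ over $U'$, and it interchanges the commuting transformations
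$\gamma_1$ and $\gamma_2$. The monodromy of $E$ over $U'$ is $\SL_2(\ZZ)$,
because two further zeros can be made to collide with type $II$. Hence $E[n]$
has no non-zero section over $U'$.

If $v$ goes to $v$, the isomorphism between the two torsors is therefore the
identity over $U'$. Then $\gamma_1$ and $\gamma_2$ act in the same way and
$c=0$. If $v$ goes to $-v$, then $2v=0$ on $U'$. For even $n$ the map
$H^1(U',E[n/2])\to H^1(U',E[n])$ is injective, so for both parities $D$ is
special.
\end{proof}

\section{The Vector Bundle of a Selmer Class}\label{bundle}
Let $n\geq 2$ and let $O$ be the zero section of $E$. The monomials in $x$ and
$y$ give a splitting
$$
\cE_0:=\pi_*\cO_E(nO)=\bigoplus_{w\in\{0,2,3,\ldots,n\}}\cO(-wd).
$$
The $n$-torsion of the smooth part of $E$ is an \'etale group scheme, and it
acts on $\PP(\cE_0)$ by translations. Twisting by $T$ we obtain a projective
bundle $\PP(\cE)$ on $\PP^1$. We set
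$$
V_0={\mathcal E}nd(\cE_0),\qquad V={\mathcal E}nd(\cE).
$$
Over $U$ the inverse image of $E[n]$ in $\SL(\cE_0)$ is a finite Heisenberg
group. Its constant linear combinations form a local system of rank $n^2$ that
generates $V_0$ and is stable under conjugation by $E[n]$. Hence
$V|_U=\VV\otimes\cO_U$ for a local system $\VV$ with finite monodromy.

Near $z_i$ the torsor is trivial and $E$ is the Tate curve $\CC^*/q^\ZZ$, with
$q$ a unit times $\Delta$. The theta functions
$$
\vartheta_k(\zeta)=\sum_{r\equiv k\ (n)}(-1)^r q^{r(r-n)/2n}\zeta^r
\qquad(k\in\ZZ/n)
$$
form a basis in which $E[n]$ acts by constant projective transformations. So
the matrix units $\varepsilon_{kl}$ for this basis are flat. Put
$$
\alpha_k=\frac{k(n-k)}{2n}\qquad(0\leq k<n),
$$
and extend this periodically. At $q=0$ the functions $q^{\alpha_k}\vartheta_k$
specialize to $1\pm\zeta^n$ and $\pm\zeta,\ldots,\pm\zeta^{n-1}$, so they form
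a frame of $\cE_0$. We have shown the following.

\begin{lemma}\label{frame}
Near $z_i$ the bundle $V$ has the frame
$(z-z_i)^{\alpha_k-\alpha_l}\varepsilon_{kl}$, where the $\varepsilon_{kl}$ are
multivalued flat sections. The sum of the exponents is $0$ and the sum of their
squares is
$$
Q=\frac{(n^2-1)(n^2+11)}{360}.
$$
\end{lemma}

The lines $\CC\vartheta_k$ are the eigenlines of $\langle\lambda\rangle$, and
two local trivializations of $T$ differ by an element of this group. So the
flat lines $\CC\varepsilon_{kl}$ are canonical up to $(k,l)\mapsto(-k,-l)$.
Before twisting, all these objects are pulled back from the moduli stack of
elliptic curves. Therefore $\VV$, with its flat lines and their exponents,
depends only on the homomorphism to $\SL_2(\ZZ)\ltimes(\ZZ/n)^2$.

De Jong and Friedman showed that $\cE$ is balanced for general $(E,v)$, see
\cite[Thm.\ 5.4]{dJF}. We need less, and include a proof by the method of
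Grauert and M\"ulich \cite[Ch.\ II, \S 2]{OSS}.

\begin{lemma}\label{spread}
If $v$ has order $n$ and $E$ is general, the summands of $V$ have degrees in
$[-n,n]$.
\end{lemma}
\begin{proof}
Let $W'$ be the connected cover of $W^\circ$ on which $v$ is defined. Consider
the smooth evaluation map ${\rm ev}$ from $\PP^1\times W'$ to the total space
of $\cO(4d)\oplus\cO(6d)$. The bundle $\PP(\cE)$ is the twist of a pullback
under ${\rm ev}$ by an \'etale torsor, so it has a flat connection along the
fibres of ${\rm ev}$. The relative tangent bundle restricts to
$\cO(-1)^{10d}$ on each $\PP^1$. Suppose that two consecutive degrees in $\cE$
differ by at least $2$, and let $\cE'$ be the corresponding step of the
Harder--Narasimhan filtration. Then the second fundamental form
$\cO(-1)^{10d}\to{\mathcal H}om(\cE',\cE/\cE')$ vanishes. So $\cE'$ is
invariant under the monodromy group $H\subset E[n]$ of $T$ on a general fibre
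of ${\rm ev}$. The Heisenberg group acts irreducibly, hence it suffices to
prove $H=E[n]$.

Restrict ${\rm ev}$ to $B=\CC\times\{(a,b)\in\CC^2:a^3\neq b^2\}$, whose
fundamental group is the braid group $B_3$. For a smooth surjection of smooth
varieties with connected general fibre, the image of $\pi_1$ of that fibre is
the kernel of the surjection on $\pi_1$, see \cite[Lemma 1.5]{Nori}. With
$W^\circ$ in place of $W'$ this kernel is normally generated by the loops
around $W-W^\circ$, so it maps onto $\pi_1(W^\circ)$. Thus the general fibre is
connected for $W'$ as well, and the same lemma applies to $W'$.

It follows that $H$ is stable under $\SL_2(\ZZ)$, say $H=n'E[n]$ with $n'|n$,
and that the monodromy of $T/H$ factors through $B_3$. The two standard
generators of $B_3$ are conjugate to a loop around a zero of $\Delta$, and
their vanishing cycles form a basis. So they have a common fixed point. Then
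$v$ is trivial modulo $n'$, whence $n'=1$.
\end{proof}

The next lemma is a form of Bolibruch's permutation lemma \cite{AB}.

\begin{lemma}\label{trivialize}
For $(E,v)$ as in Lemma \ref{spread} and for each $i$, we can make $V$ trivial
by changing the exponents at $z_i$ by integers of absolute value at most $n$.
The new exponents have sum $0$, and the sum of their squares is at most $722\,Q$.
\end{lemma}
\begin{proof}
Start with $V'=V((n-1)z_i)$, whose summands have degrees in $[-1,2n-1]$. Choose
a set of coordinates, with respect to our frame, onto which the image of
$H^0(V')$ in the fibre at $z_i$ projects isomorphically. Let $V''\subset V'$ be
the subsheaf on which these coordinates vanish at $z_i$. Then $H^1(V'')=0$ and
$H^0(V'')=H^0(V'(-z_i))$. So the largest degree of a summand drops by one,
unless it was $-1$ already. After at most $2n$ steps we reach $\cO(-1)^{n^2}$,
and we twist by $z_i$. The sum of the exponents stays $0$ because the degree
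does. The sum of the squares is at most $2Q+2n^4$, and $n^4\leq360\,Q$.
\end{proof}

\section{Local Description of a Collision}\label{local}
Consider a disc with two zeros and a coordinate $u$ in which they are $\pm1$.
The local system $\VV$ on the disc extends to $\CC-\{\pm1\}$, and the frames of
Lemma \ref{frame} extend it to a vector bundle $V_*$ on $\CC$. We say that
$V_*$ has {\sl weights} $\kappa_1,\ldots,\kappa_{n^2}$ if it has a frame
$(s_j)$ with the following property: in a flat basis, the matrix of the
$u^{-\kappa_j}s_j$ is holomorphic and invertible at $u=\infty$, as a function
of a root of $1/u$. We put
$$
R=\frac{(n^2-1)(n^2+12)}{216},\qquad
f_n(c)=\frac{36\,c(n-c)\,\big(c(n-c)+2\big)}{(n^2-1)(n^2+12)}
\quad(0\leq c<n), \eqno(2)
$$
and view $f_n$ as a function on $\ZZ/n$. Note that $Q/R<3/5$.

\begin{lemma}\label{weights}
For a disc of type $II$ or $I_2$ the bundle $V_*$ has weights with
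$\sum\kappa_j=0$ and
$$
\sum\kappa_j^2=\begin{cases}
R & \text{for type $II$},\\
4Q-R\,f_n(c) & \text{for type $I_2$ and charge $c$}.
\end{cases}
$$
\end{lemma}
\begin{proof}
For type $II$ the torsor is trivial and the monodromy is unique up to
conjugation. So we may compute with the family $y^2=x^3-3x+2u$. Let $e_w$ be
the monomial with a pole of order $w$ at $O$. The substitution $x=u^{1/3}x'$,
$y=u^{1/2}y'$ gives a family with a smooth fibre at $u=\infty$, for which the
$u^{-w/6}e_w$ form a frame. Thus the matrix units for the basis $e_w$ have
weights $(w-w')/6$, with $w,w'\in\{0,2,\ldots,n\}$. The sum of their squares
is $R$.

For type $I_2$ the trivializations of $T$ at the two zeros differ by a
translation that shifts the index of the $\vartheta_k$ by $\pm c$. So the flat
lines at the two zeros agree, and $V_*$ has the frame
$$
(u-1)^{\alpha_k-\alpha_l}(u+1)^{\alpha_{k+c}-\alpha_{l+c}}\,\varepsilon_{kl}.
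$$
The weights are the sums of the two exponents. The sum of their squares is
$4Q-2n\sum_k(\alpha_{k+c}-\alpha_k)^2$. The differences
$\alpha_{k+c}-\alpha_k$ are the numbers $c(n-c-2k)/2n$ for $0\leq k<n-c$ and
$-(n-c)(c-2k)/2n$ for $0\leq k<c$. Their squares add up to
$c(n-c)(c(n-c)+2)/12n$, which gives the formula.
\end{proof}

\section{The Bogomolov Expression and Twisting}\label{twisting}
Let $p:Y\to X'$ be a surjective morphism of smooth projective varieties whose
general fibre is a connected curve. For a torsion-free sheaf $F$ of rank $r$ on
$Y$ we put
$$
\beta(F)=p_*\Big(2c_2(F)-\frac{r-1}{r}c_1^2(F)\Big)
=p_*\Big(\frac1r c_1^2(F)-2\,{\rm ch}_2(F)\Big).
$$
Moriwaki's relative Bogomolov inequality \cite{Moriwaki} implies that
{\sl $\beta(F)$ is pseudo-effective if $F$ is semistable on the general fibre}.
The case of a vector bundle suffices for this. Indeed, passing to the double
dual can only decrease $\beta$, and a reflexive sheaf can be made locally free
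by a modification over a locus of codimension $\geq3$.

We choose a smooth projective $X'$, generically finite over $X$, over which the
equation (1), the torsor, the zeros and the flat lines are generically defined.
Let $P\to X'$ be the family of stable pointed curves and
$\Xi_1,\ldots,\Xi_N$ its sections. After enlarging $X'$, a Galois cover that
trivializes $\VV$ extends to a family of admissible covers $Y\to P$, see
\cite{ACV}. We may also assume that the fractional powers occurring below are
defined on $Y$. We replace $Y$ by a resolution. We push $\beta$ forward to $X$
and divide it by the degrees of $Y\to P$ and $X'\to X$. The result can be
computed over the general points of the divisors of $X$, and we compute
intersection numbers on $P$.

Fix an index $i$. On $Y$ we take the trivial bundle $\VV\otimes\cO_Y$ and
modify it along the inverse images of the $\Xi_j$ according to the frames of
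Lemma \ref{frame}, using at $\Xi_i$ the exponents of Lemma \ref{trivialize}.
This gives a vector bundle $V^{(i)}$ that is trivial on the general fibre. An
exponent $\mu$ at $\Xi_j$ contributes $e^{-\mu\Xi_j}-1$ to its Chern character.
Hence $c_1(V^{(i)})=0$ and
$$
\beta(V^{(i)})=Q_i\,\psi_i+Q\sum_{j\neq i}\psi_j
\qquad\text{with}\quad Q_i\leq722\,Q. \eqno(3)
$$
We now lower this class by changing $V^{(i)}$ over the boundary.

Let $e$ be an edge of type $I_2$ or $II$ of length $\ell$ in the tree of $D$,
and let $C_1$ be the tail that carries the two zeros. Suppose that $z_i$ is not
one of them. In a suitable coordinate $z$ on the adjacent component the two
zeros are $\pm\delta$ with $\ord(\delta)=\ell$, and $u=z/\delta$ is a
coordinate on $C_1$. Let $\Gamma$ be the Cartier divisor supported on $C_1$
that is given by $\delta$ for $u\neq\infty$ and by $z$ near the node. Then
$\Gamma^2=-\ell$.

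Near $C_1$ the bundle $V^{(i)}$ is a direct sum of line bundles $L_j$, where
$L_j$ is generated by $s_j$ for $u\neq\infty$ and by $u^{-\kappa_j}s_j$ near
the node. So $L_j\cdot\Gamma=-\kappa_j\ell$. Replacing $L_j$ by
$L_j(-\tau\Gamma)$ increases $2\,{\rm ch}_2$ by
$$
(2\tau\kappa_j-\tau^2)\,\ell,
$$
and this is maximal for $\tau=\kappa_j$. We make this choice for every $j$.
Since $\sum\kappa_j=0$ the first Chern class does not change, and $\beta$
decreases by
$$
\ell\sum\kappa_j^2\cdot D. \eqno(4)
$$
Along $C_1$ the new sheaf is generated by all $\delta^\kappa s$ with $s$ a
section of $V_*$ of growth $O(|u|^\kappa)$. Thus it is independent of the frame
and is defined over the generic point of the divisor.

We can gain much more if $n\geq3$, the divisor $D$ lies over $W_{I_2}$ and $v$
is trivial on $U'$. Let $C$ be the main component of the fibre, and let
$\Gamma'={\rm div}(\delta)-\Gamma$, which is supported on $C$ and has
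self-intersection $-\ell$. The unique trivialization of $T$ on $U'$ identifies
$V^{(i)}$ with $V_0$ near $C$, away from $\Gamma$ and $\Xi_i$. The Tate
parameter is a unit times $z^2$ near the node and $|\alpha_k-\alpha_l|\leq n/8$.
Therefore $V_0(-n\Gamma-n\Xi_i)\subset V^{(i)}$ near $C$.

Let $\cE'\subset\cE_0$ be the sum of the summands with $w\leq n/2$. The
subbundle $F={\mathcal H}om(\cE_0/\cE',\cE')$ of $V_0$ has rank at least
$n^2/5$ and slope at least $dn/2$. Let $G$ be the torsion-free quotient of
$V^{(i)}$ near $C$ that is generically $V_0/F$, and let $g$ be its rank. Then
$$
c_1(G)\cdot\Gamma'\leq-(d/2-2)\,n^3\ell/5 .
$$
Instead of twisting along $C_1$ we replace $V^{(i)}$ by the kernel of
$V^{(i)}\to G\otimes\cO_{n\Gamma'}$. This changes the coefficient of $D$ in
$\beta$ by
$$
2n\,c_1(G)\cdot\Gamma'+g\Big(1-\frac{g}{n^2}\Big)n^2\ell
\ \leq\ -\Big(\frac{d-4}{5}-\frac14\Big)n^4\ell\ \leq\ -d\,R\,\ell . \eqno(5)
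$$

We make these modifications over all the divisors concerned and extend the
result to a torsion-free sheaf on $Y$. It is still trivial on the general
fibre. We apply Moriwaki's theorem, average over $i$ and divide by $R$. A given
edge is excluded in (4) for only two of the $N$ values of $i$, and this loss is
bounded by $O(1/d)\psi$. So (3), (4), (5) and Lemma \ref{weights} give the
following result.

\begin{proposition}\label{bogomolov}
Let $\varphi(e)=4Q/R-f_n(c)$ for edges of type $I_2$ and charge $c$, let
$\varphi(e)=1$ for edges of type $II$, and let $\varphi(e)=0$ otherwise. Then
$$
\big(Q/R+O(1/d)\big)\,\psi-[\varphi]
$$
is pseudo-effective. For $n\geq3$ this remains true if we replace $\varphi(e)$
by $d$ for all divisors over $W_{I_2}$ along which $v$ is trivial on $U'$.
\end{proposition}

We need one more inequality, which does not involve $v$.

\begin{lemma}\label{modular}
Let $\varphi_0(e)$ be $4$ or $16$ for edges of size $2$ with $\iota=0$ or
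$\iota=2$ respectively, and $0$ for all other edges. Then $\psi-[\varphi_0]$ is
pseudo-effective.
\end{lemma}
\begin{proof}
Over the general points of the boundary divisors of $X'$ we resolve the nodes
of $P$ into chains of rational curves. By Borel's extension theorem
\cite{Borel} the $j$-invariant of the fibres of $E$ then is a morphism to
$\PP^1$. Its polar divisor is $J=\sum\Xi_i+J'$ with $J'$ vertical. The classes
$J\cdot\Xi_i$ and $J\cdot J'$ vanish, so the direct image of $-J'^2$ is
$\sum\psi_i$. On the other hand, the coefficient of a boundary divisor in this
direct image is the sum of $(k_1-k_2)^2$ over the nodes of the fibre, where
$k_1,k_2$ are the multiplicities of the two branches in $J'$. If the monodromy
around a node is
$\pm\left(\begin{smallmatrix}1&k\\0&1\end{smallmatrix}\right)$ with $k\neq0$,
then the $j$-invariant has a pole there and $|k_1-k_2|=|k|$.
\end{proof}

\section{Varying the Selmer Class}\label{varying}
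Every integer $n\geq7$ has a divisor that is either a prime $\geq7$ or one of
$$
8,\ 9,\ 10,\ 12,\ 15,\ 25.
$$
We call these numbers {\sl basic}, and in this section we assume that $n$ is
basic.

Let $n'>1$ be a divisor of $n$ and $k\in(\ZZ/n')^*$. The class $kv$ modulo $n'$
has order $n'$ and charges $kc$. The construction of Section \ref{twisting}
applies to it on the same model $X$. We take a weighted mean of the resulting
classes. Let $\bar f_{n'}(c)$ be the mean of $f_{n'}(kc)$ over
$k\in(\ZZ/n')^*$. It depends only on the order of $c$ modulo $n'$.

\begin{lemma}\label{table}
For basic $n$ there is a convex combination $f$ of the functions $\bar f_{n'}$,
in which $\bar f_{n^*}$ has coefficient at least $1/5$, such that
$f(c)\leq1.378$ for all $c\in\ZZ/n$.
\end{lemma}
\begin{proof}
For prime $n$ we take $f=\bar f_n$. For $c\neq0$ its value is
$$
\frac{6n\,(n^2+11)}{5(n-1)(n^2+12)},
$$
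which equals $84/61$ for $n=7$ and is less than $1.32$ for $n\geq11$. The other
cases follow from (2) and are listed in Table 1, with the values rounded up.
\end{proof}

\begin{center}
\begin{footnotesize}
\begin{tabular}{|c|l|l|l|}
\hline
$n$ & $n'$, or order of $c$ & coefficient of $\bar f_{n'}$ & $f(c)$\\
\hline
$8$ & $8,\,4,\,2$ & $.6,\ .3,\ .1$ & $1.329,\ 1.376,\ 1.300$\\
$9$ & $9,\,3$ & $.75,\ .25$ & $1.329,\ 1.307$\\
$10$ & $10,\,5,\,2$ & $.5,\ .4,\ .1$ & $1.282,\ 1.325,\ 1.321$\\
$12$ & $12,\,6,\,4,\,3,\,2$ & $.4,\ .2,\ .2,\ .15,\ .05$ &
$1.241,\ 1.296,\ 1.300,\ 1.303,\ 1.295$\\
$15$ & $15,\,5,\,3$ & $.6,\ .25,\ .15$ & $1.256,\ 1.259,\ 1.316$\\
$25$ & $25,\,5$ & $.8,\ .2$ & $1.251,\ 1.196$\\
\hline
\end{tabular}
\end{footnotesize}

\smallskip
Table 1.
\end{center}

\begin{definition}
We set $g_e=1.947$ for edges of type $I_2$ with charge $0$ and for the edge of
a special divisor, $g_e=0.947$ for the other edges of type $I_2$, $g_e=0.725$
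for the remaining edges of size $2$, and $g_e=0$ for edges of larger size. We
define
$$
Z=0.487\,\psi-[g_e]
$$
and write $Z_D$ for the coefficient of $D$ in $Z$.
\end{definition}

\begin{theorem}\label{big}
For basic $n$ the divisor $Z$ is big.
\end{theorem}
\begin{proof}
Take the mean of the classes of Proposition \ref{bogomolov} prescribed by Lemma
\ref{table}, and let $\rho<3/5$ be the corresponding mean of the numbers $Q/R$.
Multiply this class by $0.725$ and add $0.4868-0.725\rho>0.05$ times the class
of Lemma \ref{modular}. We find that $(0.4868+O(1/d))\psi-[g']$ is
pseudo-effective, where
$$
g'_e=1.9472-0.725\,f(c)
$$
for type $I_2$, while $g'_e=0.725$ for type $II$ and $g'_e>0.8$ for $\iota=2$.
For a special divisor the terms with $n'=n^*$ allow us to take
$g'_e\geq0.725\,d/5$ instead. Since $f(0)=0$ and $0.725\cdot1.378<1$, we have
$g'_e\geq g_e$ in all cases. Hence $Z-0.0001\,\psi$ is pseudo-effective.

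The class $\sum\psi_i$ on $\bM_{0,N}$ is the sum of the ample class $\kappa_1$
and the boundary. The map from $X$ to $\bM_{0,N}/{\mathfrak S}_N$ is
generically finite onto its image, as formula (7) below shows, and the image is
not contained in the boundary. So $\psi$ is big.
\end{proof}

\section{A Pluricanonical Form}\label{form}
Put $m=10d+1$. For a subset $S\subset\{1,\ldots,N\}$ with $m$ elements the
expression
$$
\prod_{i<j\in S}(z_i-z_j)^{-2/(m-1)}\bigwedge_{i\in S}dz_i
$$
is invariant under $\SL_2$. Dividing it by an invariant volume form of $\SL_2$
gives a volume form $\eta_S$ on $M_{0,S}$, defined up to roots of unity. It has
degree $m-3=\dim X$. We let $\Phi$ be the geometric mean of the pullbacks of
all the $\eta_S$. A suitable power of $\Phi$ is a rational pluricanonical form
on $\cW_d$, hence on $X$.

For a $k$-canonical form $\Psi$ we write $A_D(\Psi)=1+\ord_D(\Psi)/k$. This is
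its order as a logarithmic form, divided by $k$, and $\Psi$ is regular along
$D$ if and only if $A_D(\Psi)\geq1$.

Let $w=3ba'-2ab'$, where the prime denotes $d/dz$. This polynomial has degree
at most $10d-2$ and satisfies
$$
a^2w=b\Delta'-2b'\Delta,\qquad bw=a\Delta'-3a'\Delta . \eqno(6)
$$
A tangent vector $(\dot a,\dot b)$ moves $z_i$ with velocity $-H(z_i)/w(z_i)$,
where $H=3b\dot a-2a\dot b$. The map $(\dot a,\dot b)\mapsto H$ sends $W$
modulo the Euler vector $(2a,3b)$ to the space of forms of degree $10d$, and
its determinant is ${\rm Res}(a,b)$ up to a constant. Thus
$\bigwedge_{i\in S}dz_i$ is a constant multiple of
$$
{\rm Res}(a,b)\prod_{i<j\in S}(z_i-z_j)\Big/\prod_{i\in S}w(z_i) \eqno(7)
$$
times the contraction of the volume form of $W$ with the Euler field.

\begin{lemma}\label{exact}
If $D$ lies over a divisor that meets $W^\circ$, then $A_D(\Phi)=1$. If $D$
lies over $W_{I_2}$ or $W_{II}$ and its edge has length $\ell$, then
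$A_D(\Phi)/\ell$ equals $37/36+O(1/d)$ or $11/12+O(1/d)$ respectively.
\end{lemma}
\begin{proof}
The expression (7) is a unit over $W^\circ$. Up to $O(1/d)$, the proportions of
sets $S$ that contain none, one or both of two colliding zeros are $1/36$,
$10/36$ and $25/36$. At these zeros $w$ vanishes to order $1/2$ along
$W_{I_2}$ and to order $1$ along $W_{II}$. So the order of (7) in the three
cases is $0,-1/2,-1/2$ along $W_{I_2}$ and $1,0,1/2$ along $W_{II}$. Hence
$\Phi$ has orders $-35/72$ and $3/8$, up to $O(1/d)$. The ramification index of
$D$ is $2\ell$ in the first case and $2\ell/3$ in the second.
\end{proof}

For an arbitrary divisor $D$ we have two estimates. Let $\Omega$ be the
pullback of the logarithmic cotangent bundle of $\bM_{0,N}$ to the ramified
cover of our polydisc. It consists of the quadratic differentials on the stable
curves with at most simple poles at the marked points and the usual double
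poles at the nodes. Let $\cK$ be the kernel of the natural map from $\Omega$ to
the pullback of $\Omega^1_X(\log D)$. Generically $\cK$ consists of the
differentials
$$
\frac{\phi\,w}{\Delta}\,dz^2\qquad\text{with $\phi$ a polynomial of degree
$\leq2d-2$}. \eqno(8)
$$
Indeed, $\sum_i\phi(z_i)H(z_i)/\Delta'(z_i)=0$ by the residue theorem, and
$\cK$ has rank $2d-1$ by (7). Let $e^{2\pi i\theta_j}$ with $0\leq\theta_j<1$
be the eigenvalues of $\sigma$ on the fibre of $\Omega/\cK$ at $t=0$. We put
$\age(D)=\sum\theta_j$.

\begin{lemma}\label{first}
We have $A_D(\Phi)\geq\sum_e\ell_e\big(\frac56\psi_e-1\big)+\age(D)$.
\end{lemma}
\begin{proof}
Scaling $s$ of the points shows that $\eta_S$ has logarithmic order
$$
s-1-\frac{s(s-1)}{m-1}=\frac{s(m-s)}{m-1}-1
$$
along the corresponding boundary divisor of $\bM_{0,S}$. This number is
$\leq0$ for $s\in\{0,1,m-1,m\}$, where there is no such divisor. So $\eta_S$ is
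a wedge product of sections of $\Omega$, multiplied by a function of order at
least $\sum_e\ell_e(s_e(m-s_e)/(m-1)-1)$. Here $s_e$ counts the elements of $S$
on the smaller side of $e$. The mean of $s_e(m-s_e)/(m-1)$ over all $S$ is
$(m/N)\psi_e$. Finally, $\Omega/\cK$ has a basis of eigenvectors of $\sigma$,
and the image of the $j$th of them in the pullback of $\Omega^1_X(\log D)$ is
divisible by $t^{\theta_j}$.
\end{proof}

\begin{lemma}\label{second}
If $\sigma$ has $o$ orbits on the set of zeros, then
$$
A_D(\Phi)\geq\frac{N-o}{3}-3-\sum_e\ell_e\psi_e .
$$
\end{lemma}
\begin{proof}
If the tree has an edge of size $N/2$ we take its midpoint. Otherwise we take
the unique vertex all of whose branches carry fewer than $N/2$ zeros. This
point is fixed by $\sigma$. After enlarging $\nu$ it defines a smooth model of
$\PP^1$, and we choose a coordinate on it that $\sigma$ multiplies by a root of
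unity. Let $y_i$ be the value at the $i$th zero of this coordinate, or of its
inverse if that zero tends to $\infty$.

Let $\partial_1,\ldots,\partial_{m-3}$ be a basis of logarithmic vector fields
on $X$. The value of $\eta_S$ on it is the product of two factors. The first is
the $(-2/(m-1))$th power of the product of the distances between the points of
$S$. The mean of its order is
$$
-\frac mN\sum_e\ell_e\frac{h_e(h_e-1)}{N-1}\ \geq\ -\sum_e\ell_e\psi_e .
$$
The second is a determinant with rows indexed by $S$. Its columns are the
vectors $(\partial_jy_i)$ and three holomorphic columns that come from
${\mathfrak{sl}}_2$.

Restrict a column $(\partial_jy_i)$ to an orbit with $\mu$ elements. Its finite
Fourier coefficients are holomorphic eigenfunctions of $\sigma$, whose
eigenvalues run through a coset of the $\mu$th roots of unity. So, in an order
independent of $j$, they are divisible by $1,t^{1/\mu},\ldots,t^{(\mu-1)/\mu}$.
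Hence an $s\times s$ minor taken from such columns and from rows in this orbit
has order at least $s(s-1)/2\mu$. Removing a row lowers this bound by less than
$1$. By Laplace expansion the determinant has order at least
$\sum s(s-1)/2\mu-3$, where the sum runs over the orbits and $s$ counts the
elements of $S$ in the orbit. Two given indices lie in more than $2/3$ of all
sets $S$. So the mean of the sum is at least $\sum(\mu-1)/3=(N-o)/3$.
\end{proof}

\section{Extending the Forms}\label{extending}
Let $n$ be basic, let $k$ be sufficiently divisible, and let $\Theta$ be a
non-zero rational function on $X$ with ${\rm div}(\Theta)+kZ\geq0$. We shall
show that $\Psi=\Theta\Phi^k$ is regular on $X$. We have $A_D(\Psi)\geq B_D$,
where
$$
B_D:=A_D(\Phi)-Z_D .
$$

\begin{lemma}\label{codimone}
If $D$ lies over a divisor of $W$, then $B_D\geq1$.
\end{lemma}
\begin{proof}
Over $W^\circ$ we have $B_D=1$. Otherwise Lemma \ref{exact} shows that, up to
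$O(1/d)$, the quotient $B_D/\ell$ equals
$$
\tfrac{37}{36}-0.974+1.947>2,\qquad \tfrac{37}{36}-0.974+0.947>1
\qquad\text{or}\qquad \tfrac{11}{12}-0.974+0.725>\tfrac23 .
$$
By Lemma \ref{lengths} the length is at least $1/2$, $1$ and $3/2$ in these
three cases.
\end{proof}

For arbitrary $D$, Lemma \ref{first} gives
$$
B_D\geq\sum_e\ell_e\,(0.3463\,\psi_e-1+g_e)+\age(D). \eqno(9)
$$
The coefficient of each $\ell_e$ in (9) is at least $\psi_e/100$. For $h_e=2$
this holds because $g_e\geq0.725$, and for $h_e\geq3$ because
$\psi_e\geq3-O(1/d)$.

\begin{lemma}\label{bounded}
Suppose that $B_D<1$. Then near a general point of $D$ the family can be given
by an equation (1) with $(a,b)$ holomorphic. At $t=0$ its discriminant
$\Delta_0$ is non-zero, and the multiple zeros of $\Delta_0$ have total
multiplicity bounded by an absolute constant.
\end{lemma}
\begin{proof}
By (9) we have $\sum\ell_e\psi_e<100$. Lemma \ref{second} then gives
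$N-o<459$, so $\sigma$ moves fewer than $918$ zeros. Hence its order as a
permutation is bounded, and the lengths $\ell_e$ are bounded from below. It
follows that $\sum h_e\leq2\sum\psi_e$ is bounded. So one component $C$ of the
special fibre carries all but boundedly many zeros. We choose three of them
that are fixed by $\sigma$ and place them at three constant points. This gives
a coordinate $z$ over the polydisc, and we may assume that $\infty$ is a
general point of $C$.

After adjoining a root of $t$ we can rescale $(a,b)$ to have a limit
$(a_0,b_0)\neq(0,0)$. Suppose that $a_0^3=b_0^2$, so that $a_0=\chi^2$ and
$b_0=\chi^3$ with $\chi$ of degree $2d$. Let $\bar\Delta\neq0$ be the leading
coefficient of $\Delta$ in $t$. We argue as in Davenport's inequality
\cite{Davenport}. By (6), $\chi^2$ divides
$\chi\bar\Delta'-6\chi'\bar\Delta$. So at an $r$-fold zero of $\chi$ the
polynomial $\bar\Delta$ vanishes to order at least $r+1$. Then more than $2d$
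zeros lie off $C$, a contradiction. Thus $\Delta_0\neq0$.

At a simple zero of $\Delta_0$ neither $a_0$ nor $b_0$ vanishes. So we can
rescale by a unit to get $a=b=1$ at the first of our three zeros. This
normalization is unique, hence $(a,b)$ is single-valued and holomorphic.
\end{proof}

\begin{lemma}\label{minimal}
If $B_D<1$, then all zeros of $\Delta_0$ have multiplicity at most $11$.
\end{lemma}
\begin{proof}
Suppose that there is a zero of multiplicity $h\geq12$. It corresponds to an
edge of size $h$ and length $\ell$ that joins $C$ to a component $C_1$. Let
$z_0$ be the mean of the $h$ colliding zeros, which is invariant under
$\sigma$. Then $u=(z-z_0)/t^\ell$ is a coordinate on $C_1$. The automorphism
$\sigma$ acts on it as a rotation whose order $\mu$ is the denominator of
$\ell$. Since $h$ is bounded and $\ell\geq1/\mu$, the inequality (9) gives
$$
B_D\geq(0.346\,h-1)/\mu+\age(D).
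$$
This is at least $1$ for $\mu\leq3$, so we assume $\mu\geq4$.

Put $\epsilon=0$ if $u=0$ is a node or a marked point of $C_1$, and
$\epsilon=1$ otherwise. If $\epsilon=1$, the rotation permutes the branches at
finite points of $C_1$ freely, so $\mu$ divides $h$. Choose a node or marked
point $u_0\neq0,\infty$ of $C_1$. The differentials
$$
\frac{u^{j-2}\,du^2}{u^\mu-u_0^\mu}\qquad(1+\epsilon\leq j\leq\mu-1),
$$
extended by zero to the other components, span a subspace $M$ of the special
fibre of $\Omega$. They are eigenvectors of $\sigma$, and their eigenvalues are
distinct non-trivial $\mu$th roots of unity.

Put $r_0=\lceil h/6\rceil-1$. We claim that $M$ meets the special fibre of
$\cK$ in dimension at most $r_0$. Let $|\cdot|$ be the absolute value given by
the order along $C_1$. Every polynomial $\phi$ satisfies
$|t^\ell\phi'|\leq|\phi|$. So by (6) the number $|t^\ell w/\Delta|$ is at most
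$|b|/|a|^2$ and at most $|a|/|b|$. Taking weighted geometric means we get
$$
|t^\ell w/\Delta|\leq\min\big(|a|^{-1/2},|b|^{-1/3}\big)
\leq|\Delta|^{-1/6}=|t|^{-h\ell/6}.
$$
Along $C$ the function $w/\Delta$ has order $0$, because $\Delta_0$ has a
simple zero. Now take $\phi=(z-z_0)^{r_0}\phi_1$ in (8). The order of this
differential along $C$ is $\ord_C(\phi_1)$. Its order along $C_1$ is at least
$$
\ord_C(\phi_1)+(r_0+1-h/6)\,\ell\ \geq\ \ord_C(\phi_1).
$$
Such differentials form a saturated submodule of $\cK$ of corank $r_0$, and
none of them reduces to a non-zero element of $M$. This proves the claim.

With $r=\max(0,\mu-1-\epsilon-r_0)$ we conclude that
$\age(D)\geq r(r+1)/2\mu$. It remains to check that
$$
0.346\,h-1+r(r+1)/2\geq\mu .
$$
We have $\mu\leq r+\epsilon+\lceil h/6\rceil$, so it suffices that
$0.346\,h\geq\lceil h/6\rceil+1+\epsilon$. This holds for all $h\geq12$, except
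when $\epsilon=1$ and $h$ is $13$ or $14$. In those cases $\mu$ divides $h$, so
$\mu\geq7$ and $r\geq3$. Then $r(r+1)/2\geq r+3$, and the inequality holds
again. Thus $B_D\geq1$, a contradiction.
\end{proof}

\begin{proposition}\label{regular}
The form $\Psi$ is regular on $X$.
\end{proposition}
\begin{proof}
Only divisors $D$ with $B_D<1$ have to be considered. Let $\Sigma\subset W$ be
the smooth locally closed subvariety where $\Delta$ has simple zeros at the
three points chosen in Lemma \ref{bounded} and $a=b=1$ at the first of them.
Our polydisc maps to $\Sigma$, with its centre going to a point $(a_0,b_0)$. By
Lemma \ref{minimal} this Weierstrass equation is minimal, so the surface has
only rational double points. Near this point $\Sigma$ is quasi-finite over
$\cW_d$. Let $\Sigma'$ be its normalization in the pullback of $\cS$. The map
from the polydisc lifts to $\Sigma'$, and $\Psi$ is regular in codimension one
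on $\Sigma'$ by Lemma \ref{codimone}.

For a double point over $z=z_0$, the space of first order deformations is
spanned by the $(z-z_0)^j$ and $x(z-z_0)^j$ with $j\leq10$. There are boundedly
many double points and $d$ is large. Hence $\Sigma$ maps smoothly to the
product of their versal deformation spaces. By Brieskorn's theorem
\cite{Brieskorn} the family has a simultaneous resolution over a smooth Galois
cover $\widetilde\Sigma$ of the germ $\Sigma$. The Galois group is a Weyl
group, and it acts on $\widetilde\Sigma$ through a real linear representation.
The Selmer groups are subquotients of the groups $H^2(E,\ZZ/n)$, so they have
no monodromy over $\widetilde\Sigma$. Therefore $\Sigma'$ is locally
$\widetilde\Sigma/G$ for a subgroup $G$ of the Weyl group.

We finish with the argument of Reid and Tai, cf.\ \cite{HM,Tai}. The map from
the polydisc lifts to an equivariant map from a cyclic cover $t=\tau^\mu$ to
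$\widetilde\Sigma$, where $\tau\mapsto e^{2\pi i/\mu}\tau$ corresponds to some
$\gamma\in G$. If $\gamma$ is the identity or a reflection, then
$\widetilde\Sigma/\langle\gamma\rangle$ is smooth. In that case $\Psi$ is
regular on it, hence on the polydisc. Otherwise the eigenvalues
$e^{2\pi i\theta_j}$ of $\gamma$, with $0\leq\theta_j<1$, satisfy
$\sum\theta_j\geq1$. Indeed, for a real transformation this sum is half the
codimension of the fixed space. The corresponding coordinates on
$\widetilde\Sigma$ are divisible by $t^{\theta_j}$, and $\Psi$ is holomorphic
on $\widetilde\Sigma$. Hence $A_D(\Psi)\geq\sum\theta_j\geq1$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
There is an absolute constant $d_0$ such that for all $n\geq7$ and $d\geq d_0$
every irreducible component of $\cS_{n,d}$ is of general type.
\end{theorem}
\begin{proof}
For basic $n$, Proposition \ref{regular} shows that multiplication by $\Phi^k$
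embeds $H^0(X,kZ)$ in $H^0(X,kK_X)$ for all sufficiently divisible $k$. So
$K_X$ is big by Theorem \ref{big}. An arbitrary $n\geq7$ has a basic divisor
$n'$. Reduction modulo $n'$ makes each component of $\cS_{n,d}$ a finite cover
of a component of $\cS_{n',d}$.
\end{proof}

\begin{corollary}\label{noparam}
Let $n\geq7$ and $d\geq d_0$. Consider a family of elliptic surfaces of height
$d$ with a Selmer class of order $n$, parametrized by a unirational or, more
generally, a rationally connected variety. Then the moduli map to $\cW_d$ is
not dominant.
\end{corollary}
\begin{proof}
Otherwise the parameter space would dominate a component of $\cS_{n,d}$.
\end{proof}

\section{A Question}
The three inequalities in the proof of Lemma \ref{codimone} can be met, for
suitable values of the constants in $Z$, whenever the function $f$ of Lemma
\ref{table} has maximum less than $18/13$. For $n=6$ the best combination is
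$(35\bar f_6+28\bar f_3+15\bar f_2)/78$. Its value at every $c\neq0$ is exactly
$18/13$, so our method gives no conclusion.

\begin{question}
Are the components of $\cS_{6,d}$ unirational for all $d$?
\end{question}

\section{Comparison with the Known Parametrizations}
For $n=2,3,4,5$ the least possible maximum of $f$ is $9/4$, $12/7$, $72/47$ and
$54/37$. All of these exceed $18/13$, as the unirationality of $\cS_{n,d}$
requires.

The ternary cubics also give a check on the local terms of Section
\ref{twisting}. Take a general pencil of surfaces of bidegree $(d,3)$ in
$\PP^1\times\PP^2$. Here $V$ is trivial for every member, so no change of
exponents is needed and the twisted Bogomolov expression must have degree $0$.
The cuspidal cubics form a locus of degree $24$ and the reducible cubics one of
degree $21$. So the pencil has $48d$ collisions of type $II$, each of length
$3/2$, and $42d$ collisions of type $I_2$ with non-zero charge, each of length
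$1$. The lengths of all collisions add up to $12(N-1)$. Hence there are
$60d-24$ collisions of charge $0$, each of length $1/2$, and $\psi$ has degree
$288d-48$. We have $Q=4/9$, and the sums of Lemma \ref{weights} for these three
kinds of collisions are $7/9$, $4/9$ and $16/9$. Indeed,
$$
\frac49\,(288d-48)=\frac79\cdot72d+\frac49\cdot42d+\frac{16}{9}\,(30d-12).
$$

\end{document}
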